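\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Co}{\operatorname{Co}}
\renewcommand{\O}{\operatorname{O}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Singular Automorphic Products and the Leech Cusp}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1995 Borcherds asked whether the number of automorphic products of singular weight on $\O(2,l)$ is finite, and whether there are any with $l>26$. Wang and Williams answered the second question by excluding all $l\geq21$ other than $26$.

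We answer the first: for $l\geq3$ there are only finitely many such products, with no restriction on the lattice, the level or the input form. We also show that $l$ must be $3$, $4$, $5$, $6$, $8$, $10$, $12$, $14$, $18$ or $26$. All of these values are known to occur except $5$, which we leave undecided. For odd $l\geq7$ there is no modular form of singular weight at all.

The method is adapted from the proof of Schellekens' list in \cite{ELMS21}. A Weyl vector leads to a cusp without roots, the analogue of the Leech lattice, and at this cusp the problem is governed by an integrality condition on one elliptic modular form.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A non-constant holomorphic modular form on $\O(2,l)$, $l\geq3$, has weight at least $l/2-1$. This is the \emph{singular weight}, and the Fourier coefficients of a form of this weight are supported on isotropic vectors. If the form is also an automorphic product \cite{Bor95,Bor98}, then comparing its sum and product expansions gives an identity of the kind satisfied by the denominator of a Borcherds-Kac-Moody algebra. The basic example is the denominator $\Phi_{12}$ of the fake monster algebra, with $l=26$. Twisting it by elements of the Conway group $\Co_0$ produces examples with $l=4,6,8,10,12,14,18$ \cite{Bor92,Sch06,WW22}, and Igusa's theta constants are examples with $l=3$ \cite{GN98}.

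Among the open problems at the end of \cite{Bor95} is the question whether there are finitely or infinitely many singular automorphic products, and whether any exist for $l>26$. Classifications have been obtained under additional hypotheses: for square-free or prime level \cite{Sch06,Sch17}, for simple lattices \cite{DHS15,OS19}, and for lattices splitting two unimodular hyperbolic planes, with conditions on the input form \cite{DSW23,SWW23}. (See also the recent preprint \cite{SWW26}, with which we have not made a detailed comparison.) The strongest general result we know of is due to Wang and Williams \cite{WW23}. They prove that the zeros of a singular product are simple and lie on mirrors of reflections, that there is no such product for $l\geq21$ unless $l=26$, and that $\Phi_{12}$ is the only one for $l=26$. For $l\geq4$ a theorem of Ma \cite{Ma18} bounds the lattices that carry reflective forms of bounded slope. It concerns the lattices rather than the forms, whose level may be arbitrary.

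\medskip

The main goal of this paper is to answer the finiteness question. By a \emph{singular product} we mean a holomorphic modular form of singular weight whose zeros lie on rational quadratic divisors (see Definition~\ref{def:sing}). This includes every holomorphic Borcherds product of singular weight.
\begin{thm*}[Theorem~\ref{thm:finite}]
Up to constant factors and similarities of the underlying quadratic spaces there are only finitely many singular products with $l\geq3$.
\end{thm*}
We also determine the possible signatures, with one exception.
\begin{thm*}[Theorem~\ref{thm:list}]
Let $l\geq3$ and $l\neq5$. A singular product on $\O(2,l)$ exists if and only if
\[
l\in\{3,4,6,8,10,12,14,18,26\}.
\]
\end{thm*}
Compared with \cite{WW23} this removes $l=7,9,11,13,15,16,17,19,20$. We do not know whether $l=5$ occurs. In odd dimension the product structure is not even needed:
\begin{thm*}[Theorem~\ref{thm:odd}]
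If $l\geq7$ is odd, then there is no non-zero modular form of singular weight for any congruence subgroup of $\O(2,l)$.
\end{thm*}

\medskip

The strategy comes from the work of van Ekeren, Lam, Möller and Shimakura \cite{ELMS21} on holomorphic vertex operator algebras of central charge $24$. They use the Weyl vector of the weight-one Lie algebra and Kac's ``very strange formula'' to pass to the Leech lattice vertex operator algebra, which has no roots. The original algebra is then encoded in an element of $\Co_0$ with cycle shape $\prod_tt^{b_t}$, and this element is severely constrained by the fact that
\begin{equation}\label{eq:elms}
\frac{1}{24}\sum_t\frac{b_t}{t}\quad\text{is the reciprocal of a positive integer}
\end{equation}
(Lemma~6.1~(4) in \cite{ELMS21}). The number in \eqref{eq:elms} is the leading exponent of the eta product $\prod_t\eta(t\tau)^{b_t}$ at the cusp $0$.

For a general singular product there is neither a vertex operator algebra nor a Leech lattice, but both steps survive. The Weyl vector is isotropic and determines a one-dimensional cusp that meets no zero of the product. We call it a \emph{Leech cusp}. The value $\theta$ of the product at this cusp replaces the eta product, and the Weyl vector equation forces every exponent of $\theta$ to be an integer multiple of the first one. This yields \eqref{eq:elms} in general. The valence formula turns it into a bound on $l$, and a packing argument for horoballs turns it into a bound on the level.

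Isotropic Weyl vectors go back to Conway \cite{Con83}. The cusp without roots also plays a role in \cite{DSW23}, and the valence formula was used to bound signatures of lattices of prime level in \cite{Sch17}. Proposition~\ref{prop:refl} below is due to Wang and Williams.

\subsection*{Outline}
Section~\ref{sec:sing} fixes the notation and collects basic properties of singular forms. In Section~\ref{sec:weyl} we study the Leech cusp and prove the integrality condition. In Section~\ref{sec:large} we deduce the possible $l\geq12$ together with the corresponding forms $\theta$. Section~\ref{sec:odd} treats odd $l$ and completes the list of signatures. In Section~\ref{sec:finite} we prove the finiteness theorem.

\section{Modular Forms of Singular Weight}\label{sec:sing}
In this section we introduce singular forms, their Fourier-Jacobi expansions and their symmetry groups. We write $e(x)=\exp(2\pi ix)$ and $q=e(\tau)$.

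\subsection{Singular Forms and Singular Products}
Let $V$ be a rational quadratic space of signature $(2,l)$, $l\geq3$, with bilinear form $(\cdot,\cdot)$, and put $x^2=(x,x)$. By Meyer's theorem $V=V_0\oplus\Q u\oplus\Q u'$ with $u,u'$ isotropic and orthogonal to $V_0$ and $(u,u')=1$. Let $C$ be one of the two components of $\{Y\in V_0\otimes\R\,|\,Y^2>0\}$. The map
\[
Z\mapsto\hat Z=Z+u'-(Z^2/2)u
\]
identifies $\HH=V_0\otimes\R+iC$ with the Hermitian symmetric domain of $V$. The subgroup $\O^+(V)$ of $\O(V)$ preserving this domain acts on $\HH$, with automorphy factor given by $g\hat Z=j(g,Z)\widehat{gZ}$. The real translations of $\HH$ form the unipotent radical of the stabiliser of the line $\R u$.

For $k\in\frac12\Z$ we put $(F|g)(Z)=j(g,Z)^{-k}F(gZ)$, for some branch of the power. A \emph{modular form} of weight $k$ is a holomorphic function $F$ on $\HH$ with $F|g=\chi(g)F$ for all $g$ in a congruence subgroup $\Gamma$ of $\O^+(V)$, where the $\chi(g)$ are roots of unity of bounded order. It has a Fourier expansion
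\[
F(Z)=\sum_{\lambda\in V_0}A(\lambda)e((\lambda,Z)).
\]
The support $\Sigma=\{\lambda\,|\,A(\lambda)\neq0\}$ lies in a lattice and, by the Koecher principle, in the closure of $C$. A vector $r\in V$ with $r^2<0$ defines the \emph{rational quadratic divisor} $r^\perp=\{Z\in\HH\,|\,(r,\hat Z)=0\}$ and the reflection $\sigma_r\in\O^+(V)$.

\begin{defi}\label{def:sing}
A \emph{singular form} is a non-zero modular form of weight $l/2-1$. It is a \emph{singular product} if its zero set consists of finitely many $\Gamma$-orbits of rational quadratic divisors, which we call its \emph{mirrors}.
\end{defi}
The support of a singular form consists of isotropic vectors (see \cite{Bor95}, Section~3; the reader may take this as part of the definition). Holomorphic Borcherds products of weight $l/2-1$ are singular products by Theorem~13.3 in \cite{Bor98} and by \cite{Bor00}. Both notions are preserved by $F\mapsto F|g$ for $g\in\O^+(V)$ and by rescaling the quadratic form.

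\subsection{Fourier-Jacobi Expansion}
Let $F$ be a singular form. It is not constant, so $\Sigma$ contains a non-zero isotropic vector. Hence we may write the elements of $V_0$ as triples $(n,v,m)\in\Q\times E\times\Q$ with
\[
((n,v,m),(n',v',m'))=nm'+n'm-\langle v,v'\rangle.
\]
Here $(E,\langle\cdot,\cdot\rangle)$ is positive definite of dimension $f:=l-2$, and $n,m>0$ on $C$. Any given rational isotropic ray in the closure of $C$ can be made the ray of $(1,0,0)$, or that of $(0,0,1)$.

We put $Z=(\omega,-z,\tau)$, so that $((n,v,m),Z)=n\tau+\langle v,z\rangle+m\omega$, and regard $F$ as a function of $(\tau,z,\omega)$. Then
\begin{gather*}
F=\theta(\tau)+\sum_{m>0}\phi_m(\tau,z)e(m\omega),\qquad\theta=\sum_{n\geq0}A(n,0,0)q^n,\\
\phi_m=\sum_{v\in E}A(|v|^2/2m,v,m)\,q^{|v|^2/2m}e(\langle v,z\rangle).
\end{gather*}
We call $\theta$ the \emph{boundary form} of $F$. It is the value of $F$ at the one-dimensional cusp spanned by $u$ and $(1,0,0)$. The \emph{support} of $\phi_m$ is the set of those $v$ that occur in it.

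The group $\SL_2(\Q)$ embeds into $\O^+(V)$, with $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ acting by
\[
(\tau,z,\omega)\mapsto\Big(\frac{a\tau+b}{c\tau+d},\frac{z}{c\tau+d},\omega-\frac{c\langle z,z\rangle}{2(c\tau+d)}\Big),\qquad j=c\tau+d.
\]
The boundary form and the Fourier-Jacobi coefficients of $F|\gamma$ are $\theta|\gamma$ and $\phi_m|\gamma$, for the usual actions of weight $f/2$ and index $0$ and $m$, respectively. Since $\Gamma$ contains some $\Gamma(N)$, the function $\theta$ is a holomorphic modular form of weight $f/2$ for $\Gamma(N)$, with a multiplier of finite order. The matrix $S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ exchanges the lines spanned by $u$ and $(1,0,0)$.

For $x\in E$ the group $\O^+(V)$ also contains
\begin{equation}\label{eq:eichler}
(\tau,z,\omega)\mapsto(\tau,z+x\tau,\omega+\langle x,z\rangle+|x|^2\tau/2).
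\end{equation}
This map leaves $\theta$ unchanged and shifts the coefficients of $\phi_m$ by $mx$. The form $F$ is invariant under it for all $x$ in a lattice in $E$. Therefore the coefficients of each $\phi_m$ are periodic in $v$.

It follows that $\Sigma$ is not contained in a single ray, since we could take this ray to be that of $(0,0,1)$. In particular, some $\phi_m$ with $m>0$ is non-zero, whichever coordinates we choose.

\subsection{Symmetries}
Let $\Gamma_F$ be the group of all $g\in\O^+(V)$ with $F|g\in\C^\times F$.
\begin{lem}\label{lem:disc}
The group $\Gamma_F$ of a singular form is discrete and preserves a lattice in $V$.
\end{lem}
\begin{proof}
The stabiliser of $\C F$ in $\O^+(V\otimes\R)$ is closed and contains $\Gamma$. By Borel's density theorem its Lie algebra is an ideal of the simple Lie algebra $\mathfrak{so}(2,l)$. Since $\Sigma$ has more than one element, $F$ is not an eigenfunction of all real translations, so this ideal is zero. Hence $\Gamma_F$ is discrete and contains $\Gamma$ with finite index. The sum of the finitely many $\Gamma_F$-translates of a $\Gamma$-invariant lattice is $\Gamma_F$-invariant.
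\end{proof}

\begin{prop}[cf.\ \cite{WW23}]\label{prop:refl}
If a singular form $F$ vanishes on $r^\perp$, then the zero is simple and $\sigma_r\in\Gamma_F$. If $r^\perp$ is the hyperplane $(\alpha,Z)=\kappa$ with $\alpha\in V_0$ and $\kappa\in\Q$, then
\begin{equation}\label{eq:refl}
A(\sigma_\alpha\lambda)=-A(\lambda)\,e\big(2\kappa(\lambda,\alpha)/\alpha^2\big)\quad\text{for all }\lambda\in V_0.
\end{equation}
\end{prop}
\begin{proof}
The space $V$ contains an isotropic plane, so $r$ is orthogonal to a non-zero isotropic vector. By Witt's theorem we may assume that this vector is $u$. Then $r^\perp$ is a hyperplane $(\alpha,Z)=\kappa$ with $\alpha^2<0$.

Write $Z=Z'+\kappa\alpha/\alpha^2$ with $Z'\perp\alpha$. The only isotropic vectors with the same projection to $\alpha^\perp$ as a given isotropic $\lambda$ are $\lambda$ and $\sigma_\alpha\lambda$. Put
\[
A_+=A(\lambda)e(\kappa(\lambda,\alpha)/\alpha^2),\qquad A_-=A(\sigma_\alpha\lambda)e(-\kappa(\lambda,\alpha)/\alpha^2).
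\]
Comparing Fourier coefficients in $Z'$ gives $A_++A_-=0$, where $A_+=A_-=0$ if $(\lambda,\alpha)=0$. This is \eqref{eq:refl}, and it says that $F(\sigma_rZ)=-F(Z)$.

If the derivative of $F$ in the direction $\alpha$ also vanished on the hyperplane, then $(\lambda,\alpha)(A_+-A_-)=0$ for all $\lambda$, and $F$ would be zero.
\end{proof}

\section{The Weyl Vector and the Leech Cusp}\label{sec:weyl}
In this section we prove the analogue of the integrality condition in \cite{ELMS21}. Let $F$ be a singular product. We choose the coordinates so that $\theta\neq0$, and we then call the corresponding one-dimensional cusp a \emph{Leech cusp}. For $F=\Phi_{12}$ it is the cusp of the Leech lattice, and $\theta=\eta^{24}$.

\begin{lem}\label{lem:near}
There are a lattice in $V_0\times\Q$ and a constant $B$ with the following property. Every zero $Z$ of $F$ with $(\Im Z)^2>B$ lies on a mirror of the form $(\beta,Z)+b=0$, with $(\beta,b)$ in this lattice and $0<-\beta^2\leq B$.
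\end{lem}
\begin{proof}
There are finitely many orbits of mirrors. So they are given by vectors $r=\beta+pu'+bu$ of bounded norm in a fixed lattice in $V$, and their equations are $(\beta,Z)+b-pZ^2/2=0$.

For $p\neq0$ the equation reads $(Z-\beta/p)^2=r^2/p^2$. Write $Z-\beta/p=X+iY$. Then $(X,Y)=0$, so $X^2\leq0$, and $Y^2=X^2-r^2/p^2\leq-r^2/p^2$. This is bounded because $p$ lies in a discrete set. For $p=0$ we have $\beta^2=r^2$.
\end{proof}

\begin{prop}\label{prop:unit}
The boundary form $\theta$ has no zero in the upper half-plane.
\end{prop}
\begin{proof}
As $s\to\infty$, the function $F(\tau,0,is)$ tends to $\theta(\tau)$ locally uniformly. Suppose that $\theta(\tau_0)=0$. By Hurwitz's theorem $F(\tau_s,0,is)=0$ for large $s$ and points $\tau_s\to\tau_0$. By Lemma~\ref{lem:near} this zero lies on a mirror with $\beta=(n,v,m)$ and
\[
n\tau_s+ims+b=0,\qquad|v|^2-2nm\leq B.
\]
If $m\neq0$, then $-2nm=2m^2s/\Im\tau_s$. This exceeds $B$ for large $s$, as $m$ lies in a discrete set. Hence $m=0$ and therefore $n=b=0$. But then the mirror contains all points with $z=0$, so that $\theta=0$, a contradiction.
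\end{proof}

Let $n_0$ be the first exponent of $\theta$ and $m_0$ the least $m>0$ with $\phi_m\neq0$. We call $\rho=(n_0,0,0)$ the \emph{Weyl vector}.
\begin{thm}\label{thm:weyl}
Suppose that $n_0>0$. Let $\lambda\in\Sigma$ have last coordinate $m_0$, and put $\alpha=\lambda-\rho$. Then:
\begin{enumerate}
\item $F$ vanishes on the hyperplanes $(\alpha,Z)=\kappa$ for all $\kappa$ in a coset of $\Z$ in $\Q$.
\item $(\lambda',\alpha)\in n_0m_0\Z$ for all $\lambda'\in\Sigma$, that is, $F$ is invariant under translation by $\alpha/n_0m_0$.
\item Every exponent of $\theta$ is an integer multiple of $n_0$.
\end{enumerate}
\end{thm}
\begin{proof}
Since $\lambda$ and $\rho$ are isotropic, the Weyl vector equation
\[
(\rho,\alpha)=-\alpha^2/2=n_0m_0
\]
holds. The vector $Y=\lambda+\rho$ lies in $C\cap\alpha^\perp$. For $\lambda'=(n',v',m')\in\Sigma$ we have $(\lambda',Y)=(\lambda',\lambda)+n_0m'$.

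If $m'>0$, this is at least $n_0m_0$, with equality only for $\lambda'=\lambda$. If $m'=0$, it equals $n'm_0\geq n_0m_0$, with equality only for $\lambda'=\rho$. So $(\cdot,Y)$ attains its minimum on $\Sigma$ exactly at $\rho$ and $\lambda$.

Only finitely many elements of $\Sigma$ come close to this minimum, so the same is true after a small perturbation of $Y$ inside $\alpha^\perp$. We perturb $Y$ so that the only vectors in $V_0$ orthogonal to it are the multiples of $\alpha$.

For $\zeta\in\C$ put $Z_s(\zeta)=\zeta\alpha/\alpha^2+isY$. By dominated convergence
\[
F(Z_s(\zeta))\,e\big(-(\rho,Z_s(\zeta))\big)\longrightarrow A(\rho)+A(\lambda)e(\zeta)\qquad(s\to\infty)
\]
locally uniformly in $\zeta$. The zeros of the limit form a coset of $\Z$ in $\C$. Let $\kappa$ be one of them. By Hurwitz's theorem there are $\zeta_s\to\kappa$ with $F(Z_s(\zeta_s))=0$. For large $s$ this zero lies on a mirror $(\beta_s,Z)+b_s=0$ as in Lemma~\ref{lem:near}.

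Taking imaginary parts, we see that $\beta_s$ is orthogonal to $Y+(\Im\zeta_s)\alpha/s\alpha^2$, which tends to $Y$. Only finitely many lattice vectors of bounded norm are orthogonal to some point of a given compact subset of $C$. So $\beta_s=\beta$ is constant along a sequence $s\to\infty$. Then $(\beta,Y)=0$, and $\beta$ is a multiple of $\alpha$.

The mirror is therefore the hyperplane $(\alpha,Z)=\zeta_s$, and $\zeta_s$ lies in a fixed discrete subset of $\Q$. Hence $\zeta_s=\kappa$ for large $s$ in the sequence. This proves (1).

Now apply \eqref{eq:refl} to $\lambda'\in\Sigma$, once with $\kappa$ and once with $\kappa+1$. We obtain $2(\lambda',\alpha)/\alpha^2\in\Z$, which is (2). For $\lambda'=(n,0,0)$ this reads $nm_0\in n_0m_0\Z$, which is (3).
\end{proof}
The theorem applies equally to $F|\gamma$ for every $\gamma\in\SL_2(\Q)$, and so it constrains $\theta$ at each of its cusps.

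\section{Signatures of Large Dimension}\label{sec:large}
In this section we combine Theorem~\ref{thm:weyl} with the valence formula. We keep the assumptions of Section~\ref{sec:weyl}.

Let $\Gamma_\theta$ be the stabiliser of $\C\theta$ in $\PSL_2(\R)$. It is closed and contains the image of $\Gamma(N)$. It is a proper subgroup, since an eigenfunction of all translations and dilations is constant, while $\theta$ has positive weight. As in Lemma~\ref{lem:disc} it is therefore discrete. So $\Gamma_\theta$ is commensurable with $\PSL_2(\Z)$ and lies in the commensurator $\PGL_2(\Q)^+$. In particular, its cusps are the points of $\mathbb{P}^1(\Q)$, and its elliptic elements have order $2$, $3$, $4$ or $6$.

Let $\Delta$ be a subgroup of finite index in $\Gamma_\theta$ and $x=\gamma\infty$ a cusp, with $\gamma\in\SL_2(\Q)$. We write $n(\gamma)$ for the first exponent of $\theta|\gamma$ and $w$ for the width of $\infty$ in $\gamma^{-1}\Delta\gamma$. Then $t_x=w\,n(\gamma)$ is the order of $\theta$ at $x$. By Proposition~\ref{prop:unit} the valence formula reads
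\begin{equation}\label{eq:val}
\sum_{x\in\Delta\backslash\mathbb{P}^1(\Q)}t_x=\frac{f}{8\pi}\operatorname{area}(\Delta),
\end{equation}
where $\operatorname{area}(\Delta)$ is the hyperbolic area of a fundamental domain.

\begin{prop}\label{prop:recip}
For $\Delta=\Gamma_\theta$ each $t_x$ is zero or the reciprocal of a positive integer.
\end{prop}
\begin{proof}
Suppose that $n(\gamma)>0$. By Theorem~\ref{thm:weyl}~(3) the function $\theta|\gamma$ is invariant under $\tau\mapsto\tau+1/n(\gamma)$. So $1/n(\gamma)$ is an integer multiple of $w$.
\end{proof}

The eta product of cycle shape $\prod_tt^{b_t}$ is $\prod_t\eta(t\tau)^{b_t}$.
\begin{thm}\label{thm:large}
Let $F$ be a singular product with $l\geq12$. Then $l\in\{12,14,18,26\}$. Up to a constant and the action of $\PGL_2(\Q)^+$, the value of $F$ at a Leech cusp is the eta product of cycle shape
\begin{gather*}
1^{24}\quad(l=26),\qquad1^82^8\quad(l=18),\\
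1^63^6\text{ or }2^{12}\quad(l=14),\qquad1^42^24^4\quad(l=12).
\end{gather*}
\end{thm}
These are exactly the cycle shapes of rank at least $10$ that occur for Schellekens' list in \cite{ELMS21}.
\begin{proof}
Suppose that $\Gamma_\theta$ has genus $g$, $h$ classes of cusps and elliptic points of orders $e_1,\ldots,e_s$. Put
\[
\mu=\frac{\operatorname{area}(\Gamma_\theta)}{2\pi}=2g-2+h+\sum_{i=1}^s\Big(1-\frac1{e_i}\Big).
\]
By \eqref{eq:val} and Proposition~\ref{prop:recip} we have $f\mu=4\sum_xt_x\leq4h$. Since $f\geq10$, this gives $0<\mu\leq2h/5$. Hence $g=0$ and $h\leq3$. Moreover:
\begin{itemize}
\item If $h=3$, then $s=0$.
\item If $h=2$, then $s=1$ and $e_1\in\{2,3,4\}$.
\item If $h=1$, then $s=2$ and $(e_1,e_2)$ is $(2,3)$, $(2,4)$, $(2,6)$ or $(3,3)$.
\end{itemize}
So $\Gamma_\theta$ is a triangle group. Table~\ref{table:tri} lists, for each of these groups, all orders allowed by Proposition~\ref{prop:recip} for which $f=4\sum_xt_x/\mu$ is an integer at least $10$. For the type $(4,\infty,\infty)$ the only value $f\geq10$ is $32/3$, so this type does not appear.

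\begin{table}[ht]
\[
\begin{array}{llclrl}
\text{Type}&\text{Model}&\mu&\text{Orders}&f&\text{Shape}\\\hline\hline
(2,3,\infty)&\PSL_2(\Z)&1/6&1&24&1^{24}\\
&&&1/2&12&1^{12}\\\hline
(2,4,\infty)&\Gamma_0(2)^+&1/4&1&16&1^82^8\\\hline
(2,6,\infty)&\Gamma_0(3)^+&1/3&1&12&1^63^6\\\hline
(3,3,\infty)&\text{index $2$ in }\PSL_2(\Z)&1/3&1&12&1^{12}\\\hline
(2,\infty,\infty)&\Gamma_0(2)&1/2&1,\,1&16&1^82^8\\
&&&1,\,1/2&12&2^{12}\\
&&&1,\,1/4&10&1^{-4}2^{14}\\\hline
(3,\infty,\infty)&\Gamma_0(3)&2/3&1,\,1&12&1^63^6\\\hline
(\infty,\infty,\infty)&\Gamma_0(4)&1&1,\,1,\,1&12&2^{12}\\
&&&1,\,1,\,1/2&10&1^42^24^4
\end{array}
\]
\caption{The cases in the proof of Theorem~\ref{thm:large}.}\label{table:tri}
\end{table}

A triangle group is determined by its type up to conjugation in $\PSL_2(\R)$. An element conjugating $\Gamma_\theta$ to the model in the table commensurates $\PSL_2(\Z)$, so it lies in $\PGL_2(\Q)^+$. The normaliser of each model realises every permutation of its classes of cusps.

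A form without zeros in the upper half-plane is determined up to a constant by its weight and its orders at the cusps, and the eta product in the last column has the required weight and orders. Finally, $\tau\mapsto2\tau$ takes $1^{12}$ to $2^{12}$, and $\tau\mapsto\tau+1/2$ takes $1^42^24^4$ to a multiple of $1^{-4}2^{14}$.
\end{proof}

\section{Signatures of Odd Dimension}\label{sec:odd}
In this section $F$ is any singular form and $f$ is odd. We show that the exponents of $\theta$ lie in finitely many classes of $\Q^\times/\Q^{\times2}$, and we then use the following result.
\begin{prop}[\cite{Vig77}, see also \cite{Bru98}]\label{prop:vig}
Let $\sum_{n\geq0}a_nq^n$ be a non-zero holomorphic modular form of weight $k\in\frac12+\Z$ for $\Gamma_0(4N)$ with a Dirichlet character. If the $n>0$ with $a_n\neq0$ lie in finitely many square classes, then $k=1/2$ or $k=3/2$.
\end{prop}

Let $\psi$ be the multiplier of $\sum_{n\in\Z}q^{n^2}$ on $\Gamma_0(4)$. For $M\in\Z_{>0}$ consider the Jacobi theta functions
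\[
\vartheta_{M,r}(\tau,\zeta)=\sum_{x\equiv r\bmod2M}q^{x^2/4M}e(x\zeta)
\]
of weight $1/2$ and index $M$. For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(\Z)$ with $b\equiv c\equiv0\pmod{4M}$ they satisfy
\begin{equation}\label{eq:theta}
\vartheta_{M,r}|\gamma=\psi(\gamma)\Big(\frac Md\Big)\vartheta_{M,ar}
\end{equation}
(see Proposition~2.1 in \cite{Shi73} and Section~5 in \cite{EZ85}).

\begin{lem}\label{lem:squares}
There is a multiple $N_0$ of $4$ such that $F|\gamma=\psi(\gamma)^fF$ for all $\gamma\in\Gamma(N_0)$. The $m>0$ with $A(0,0,m)\neq0$ lie in finitely many square classes.
\end{lem}
\begin{proof}
Fix $m>0$ and an orthogonal basis $v_1,\ldots,v_f$ of $E$, and put $M_i=m/(2|v_i|^2)$. Dividing the basis by an integer $R$ multiplies the $M_i$ by $R^2$, while it multiplies the periods of the coefficients of $\phi_m$ only by $R$. So we may assume that the $M_i$ are integers, that the support of $\phi_m$ lies in $\bigoplus_i\Z v_i$, and that the coefficients have period $2M_i$ in the $i$-th coordinate.

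Then $\phi_m$ is a linear combination of the products $\prod_i\vartheta_{M_i,r_i}(\tau,\langle v_i,z\rangle)$. Put $D_m=\prod_iM_i$. As $f$ is odd, $D_m$ lies in the square class of $2m\det(E)$.

Choose $m_1>0$ with $\phi_{m_1}\neq0$ and put $N_0=4ND_{m_1}$. For $\gamma\in\Gamma(N_0)$ we have $\phi_{m_1}|\gamma=\chi(\gamma)\phi_{m_1}$, and \eqref{eq:theta} gives $\chi(\gamma)=\psi(\gamma)^f$. This is the first assertion.

Now suppose that $A(0,0,m)\neq0$. Let $d\equiv1\pmod{N_0}$ be prime to $D_m$. Choose $\gamma\in\SL_2(\Z)$ congruent to $\operatorname{diag}(d^{-1},d)$ modulo $4D_mN_0$, so that $\gamma\in\Gamma(N_0)$. By \eqref{eq:theta} the coefficient of $v=0$ in $\phi_m|\gamma$ is
\[
\psi(\gamma)^f\Big(\frac{D_m}d\Big)A(0,0,m).
\]
By the first assertion it also equals $\psi(\gamma)^fA(0,0,m)$. Hence $\big(\frac{D_m}d\big)=1$ for all such $d$, so the conductor of the character $\big(\frac{D_m}\cdot\big)$ divides $N_0$. This leaves finitely many square classes for $D_m$, and hence for $m$.
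\end{proof}

\begin{thm}\label{thm:odd}
There is no singular form if $l\geq7$ is odd.
\end{thm}
\begin{proof}
Let $F$ be a singular form with $l$ odd, in coordinates with $\theta\neq0$. The exchange of $\tau$ and $\omega$ is the reflection in $(-1,0,1)$ and lies in $\O^+(V)$. Apply Lemma~\ref{lem:squares} to the singular form $(F|\gamma)(\omega,z,\tau)$ for $\gamma\in\SL_2(\Z)$. It shows that the positive exponents of $\theta|\gamma$ lie in finitely many square classes.

By the first part of the lemma, $\theta(N_0\tau)$ is a modular form of weight $f/2$ for $\Gamma_1(N_0^2)$. Its components under the diamond operators are linear combinations of functions $(\theta|\gamma)(N_0\tau)$ with $\gamma\in\SL_2(\Z)$. One of these components is non-zero, and Proposition~\ref{prop:vig} applies to it. Thus $f\leq3$, that is, $l\leq5$.
\end{proof}

\begin{thm}\label{thm:list}
Let $l\geq3$ and $l\neq5$. A singular product on $\O(2,l)$ exists if and only if $l\in\{3,4,6,8,10,12,14,18,26\}$.
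\end{thm}
\begin{proof}
The condition is necessary by Theorems \ref{thm:large} and~\ref{thm:odd}. For $l=3$ a theta constant of degree $2$ is a Borcherds product of weight $1/2$ \cite{GN98}. For the other values take the twisted denominators of the fake monster algebra for the cycle shapes
\[
1^123^1,\quad1^211^2,\quad1^37^3,\quad1^45^4,\quad1^42^24^4,\quad1^63^6,\quad1^82^8,\quad1^{24}.
\]
They are holomorphic Borcherds products of singular weight with $l=4$, $6$, $8$, $10$, $12$, $14$, $18$ and $26$, respectively \cite{Bor95,Sch06,WW22}.
\end{proof}

\begin{rem}
The conditions we found on $\theta$ do not rule out $l=5$. The form $\eta^3=\sum_{n>0}\big(\frac{-4}n\big)nq^{n^2/8}$ has weight $3/2$ and no zeros, and its exponents are square multiples of the first one. We do not know whether it is the boundary form of a singular product.
\end{rem}

\section{Finiteness}\label{sec:finite}
In this section we show that $\Gamma_F$ contains one of finitely many arithmetic groups and deduce the main result. The first step is to find two cusps of $\theta$ that are close to each other.

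\begin{lem}\label{lem:horo}
Let $F$ be a singular product with $\theta\neq0$. After replacing $F$ by $F|\gamma$ for a suitable $\gamma\in\SL_2(\Q)$, the first exponents $n_0$ of $\theta$ and $n_0'$ of $\theta|S$ satisfy $n_0n_0'>1/26^2$.
\end{lem}
\begin{proof}
For a cusp $x=\gamma\infty$ define the horoball
\[
B_x=\gamma\{\tau\,|\,26\,n(\gamma)\Im\tau>1\},
\]
which is empty if $n(\gamma)=0$. It depends only on $x$, and the image $\Delta$ of $\Gamma(N)$ in $\PSL_2(\R)$ permutes these horoballs. The quotient of $B_x$ by the stabiliser of $x$ in $\Delta$ has area $26t_x$.

If the horoballs were pairwise disjoint, then $26\sum_xt_x\leq\operatorname{area}(\Delta)$. By \eqref{eq:val} this would mean $26f\leq8\pi$, which is false. So two of them meet, and we move their cusps to $\infty$ and $0$. Then $B_\infty$ is the half-plane $\Im\tau>1/(26n_0)$, and $B_0$ is a disc of diameter $26n_0'$ tangent to the real line. They meet only if $26^2n_0n_0'>1$.
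\end{proof}

The next result produces the integer corresponding to \eqref{eq:elms}. Indeed, if $\theta$ is the eta product of a cycle shape of degree $24$, then $n_0=1$ and $n_0'=\frac1{24}\sum_tb_t/t$.

\begin{prop}\label{prop:normal}
Let $F$ be a singular product. After applying a similarity there are a positive integer $K<26^2$ and an even lattice $L$ of full rank in $E$ such that:
\begin{enumerate}
\item $KL^*\subseteq L$, where $L^*$ is the dual lattice.
\item $F$ vanishes on the hyperplane $\tau=\omega$.
\item $F|S$ is invariant under translation by $(K|v|^2/2-1,Kv,K)$ for all $v\in L^*$.
\end{enumerate}
\end{prop}
\begin{proof}
We begin with $F$ as in Lemma~\ref{lem:horo} and put $K=1/(n_0n_0')<26^2$. Rescaling $\tau$, $\omega$ and the quadratic form on $E$ is a similarity that does not change $n_0n_0'$. So we may assume that $n_0=m_0=1$ and $n_0'=1/K$. The least positive index in the Fourier-Jacobi expansion of $F|S$ is then also $1$.

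Let $X$ and $X'$ be the supports of $\phi_1$ and $\phi_1|S$. From
\[
(\phi_1|S)(\tau,z)=\tau^{-f/2}e(-\langle z,z\rangle/2\tau)\,\phi_1(-1/\tau,z/\tau)
\]
we see that $S$ converts the translation $z\mapsto z+y$ into the map \eqref{eq:eichler} with $x=y$. So this translation leaves $X$ unchanged and shifts $X'$ by $y$.

We now make three substitutions, none of which changes $\theta$. By \eqref{eq:eichler} we arrange that $0\in X$. By Theorem~\ref{thm:weyl}~(1) with $\lambda=(0,0,1)$, the form $F$ then vanishes on a hyperplane $\omega-\tau=\kappa$, and a translation of $\omega$ makes $\kappa=0$. Finally, a translation of $z$ achieves $0\in X'$ without affecting $X$ or this hyperplane. This gives (2).

Let $L$ and $L'$ be the lattices generated by $X$ and $X'$. They have full rank because the supports are periodic. For $v\in E$ put $\lambda_v=(|v|^2/2,v,1)$, so that $(\lambda_v,\lambda_{v'})=|v-v'|^2/2$. Theorem~\ref{thm:weyl}~(2), applied to $F$ and to $F|S$, shows that
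\[
|v-v'|^2\in2\Z\quad(v,v'\in X),\qquad K|v-v'|^2\in2\Z\quad(v,v'\in X').
\]
Since $X$ and $X'$ contain $0$, the lattice $L$ is even and $KL'\subseteq L'^*$.

The function $\phi_1$ is invariant under $z\mapsto z+y$ for $y\in L^*$, so $X'$ is invariant under the shift by $y$. Hence $L^*\subseteq X'\subseteq L'$. Dualising gives $L'^*\subseteq L$, and therefore
\[
KL^*\subseteq KL'\subseteq L'^*\subseteq L.
\]
This is (1). It implies $KL\subseteq L$, so $K$ is an integer.

As $L^*\subseteq X'$, Theorem~\ref{thm:weyl}~(2) applies to $F|S$ with $\lambda=\lambda_v$ and $\rho=(1/K,0,0)$ for every $v\in L^*$. This is (3).
\end{proof}

We need one result on discrete groups. A \emph{horospherical subgroup} is the unipotent radical of a proper parabolic subgroup.
\begin{prop}[\cite{BM20}, Theorem~1.1; see also \cite{Oh98}]\label{prop:bm}
Let $G$ be a simple real algebraic group of real rank at least $2$. A discrete, Zariski-dense subgroup of $G$ that contains a lattice of a horospherical subgroup is a lattice in $G$.
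\end{prop}

\begin{thm}\label{thm:finite}
Up to constant factors and similarities of the underlying quadratic spaces there are only finitely many singular products with $l\geq3$.
\end{thm}
\begin{proof}
We normalise $F$ as in Proposition~\ref{prop:normal}. By Theorem~\ref{thm:large} the rank $f$ of $L$ is at most $24$, and its determinant is at most $K^f$. So there are finitely many pairs $(L,K)$ up to isometry. We fix one of them, which also fixes $V$, and show that it admits only finitely many $F$.

The vectors in Proposition~\ref{prop:normal}~(3) generate a lattice $T$ in $V_0$. It has full rank, since it contains $(-1,0,K)$ and, for $v\in L^*$, the vectors $(K|v|^2/2,Kv,0)$ and $(K|v|^2,0,0)$. We regard $T$ as a group of translations, put $\delta=(-1,0,1)$ and define
\[
\Gamma_0=\langle STS^{-1},\sigma_\delta\rangle.
\]
This group depends only on $(L,K)$. By Propositions \ref{prop:normal} and~\ref{prop:refl} it is contained in $\Gamma_F$, so it is discrete.

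The group $STS^{-1}$ is a lattice in the unipotent radical of the stabiliser of the line through $(1,0,0)$. Its conjugate under $\sigma_\delta$ is a lattice in the unipotent radical belonging to $(0,0,1)$. These two vectors are not orthogonal, so the two parabolic subgroups are opposite, and the two lattices generate a Zariski-dense subgroup of $\operatorname{SO}(V)$. By Proposition~\ref{prop:bm}, $\Gamma_0$ is a lattice in $\O^+(V\otimes\R)$.

Let $M_0$ and $M$ be the $\Z$-spans of the orbits $\Gamma_0\delta$ and $\Gamma_F\delta$. They span $V$ by Zariski density, and they are lattices by Lemma~\ref{lem:disc}. For $r,r'\in\Gamma_F\delta$ we have $r^2=r'^2=-2$. The element $\sigma_r\sigma_{r'}$ of $\Gamma_F$ preserves $M$, so its trace $l-2+(r,r')^2$ is an integer. Since $(r,r')$ is rational, it is an integer too. Thus $M$ is integral and
\[
M_0\subseteq M\subseteq M_0^*.
\]
As $M_0$ depends only on $(L,K)$, there are finitely many possibilities for $M$. We fix $M$ as well. The group $\Gamma_0$ has finite index in $\O(M)$.

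By Proposition~\ref{prop:refl} every mirror of $F$ is $r^\perp$ for a primitive $r\in M$ with $\sigma_r\in\Gamma_F\subseteq\O(M)$. Then $2r/r^2\in M^*$, so $r^2$ divides $2\det(M)$. Such vectors fall into finitely many $\Gamma_0$-orbits. The divisor of $F$ is $\Gamma_0$-invariant and has only simple components. Hence there are finitely many possible divisors.

Finally, suppose that two singular products on $V$ have the same divisor. A power of their quotient is a holomorphic modular form of weight $0$, which is constant by the Koecher principle. So the two products are proportional.
\end{proof}

We have not carried out the enumeration of the finitely many singular products. It would in particular decide the case $l=5$.

\end{document}
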